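\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Rig}{\mathrm{Rig}}
\newcommand{\RW}{\mathrm{RW}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Conservation laws with trivial characteristics\\ in Ricci-flat geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each Ricci-flat holonomy group on Berger's list, we classify the scale-invariant curvature integrands that define conservation laws with trivial characteristics. Up to natural divergences, they are the characteristic forms for $SO(n)$, $SU(m)$, $G_2$ and $\Spin(7)$. For the hyperk\"ahler equation in Pleba\'nski's form, they are exactly the Rozansky--Witten integrands, and the only relations among these are antisymmetry and IHX.
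\end{abstract}

\section{Introduction}

If a conservation law has a trivial characteristic, its charge does not change when a solution is deformed. Such laws form the groups $E_2^{0,q}$ of the $\mathcal C$-spectral sequence~\cite{Vin}, and they serve as the rigid characteristic classes of a differential equation~\cite{Tsu}. Motivated by a question of Olver~\cite{Olv}, Druzhkov~\cite{Dru} recently gave a non-trivial example that is not of topological origin. His construction starts from an equation in $n$ independent variables and a horizontal $n$-form whose first variation on the equation is a total divergence. Once a dummy variable is added, the form becomes a conservation law with a trivial characteristic. The next problem is to find all such forms for a given equation.

In geometry one asks for forms that do not depend on coordinates, since these can be integrated over closed manifolds. For unconstrained metrics the answer is known. By Gilkey's theorem~\cite{Gil}, a curvature integrand whose integral is independent of the metric is a characteristic form plus a divergence. Alexakis and Hirachi~\cite{AH} proved the K\"ahler analogue. These proofs use the freedom to vary the metric or its potential arbitrarily. A field equation removes this freedom, and it also changes the answer. Rozansky and Witten~\cite{RW} attached a deformation invariant of hyperk\"ahler $4r$-manifolds to every trivalent graph with $2r$ vertices (see also~\cite{Kap,Kon,HS}). This leads to three questions. Are there further invariants of this kind, possibly involving derivatives of the curvature? Are there analogues for Calabi--Yau, $G_2$ or $\Spin(7)$ metrics? Does integration by parts give relations beyond IHX?

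We answer all three in the negative. Let $\Rig(G)$ be the space of scale-invariant curvature integrands with trivial characteristics for the holonomy group $G$, modulo natural divergences (Definition~\ref{def:rigid}). We prove that
\begin{align*}
&\Rig(G)\cong (S^{n/2}\g)^G\quad\text{for}\quad G=SO(n),\ SU(m),\ G_2,\ \Spin(7),\\
&\Rig(Sp(r))\cong\mathcal A_r .
\end{align*}
The first space is that of characteristic forms, and it is zero for odd $n$. The space $\mathcal A_r$ is spanned by the oriented trivalent graphs with $2r$ vertices, modulo antisymmetry and IHX. Thus trivalent graph homology is an invariant of the hyperk\"ahler equation itself. For $SO(n)$, $G_2$ and $\Spin(7)$, we also find all closed natural forms of degree less than $n$. To our knowledge, these classifications are new.

Earlier work on the horizontal cohomology of field equations includes the general theory of Bryant and Griffiths~\cite{BG}, the classification of symmetries of the four-dimensional Einstein equations by Anderson and Torre~\cite{AT}, and the local BRST cohomology surveyed in~\cite{BBH}. Like~\cite{AH,BBH}, we argue by induction on the polynomial degree. Two further ideas come from physics: the description of integrands by their values on plane waves~\cite{HLMM}, and multi-wave solutions with nilpotent amplitudes~\cite{RS}. We show that a trivial characteristic forces the leading term to vanish on generic plane waves. The problem then becomes the computation of a torsion submodule.

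Section~\ref{s2} fixes notation. Section~\ref{s3} contains the reduction to plane waves. Section~\ref{s4} treats the groups $SO(n)$, $G_2$, $\Spin(7)$ and $SU(m)$, and Section~\ref{s5} treats $Sp(r)$. Two auxiliary statements are proved in the appendices.

All forms and representations are complexified. We assume that $n\geqslant5$. In dimension four the problem is trivial, since the only candidates are the squared norms of the two halves of the Weyl tensor.

\section{Basic notation and concepts}\label{s2}

\subsection{Differential equations}

We denote by $\E$ the infinite prolongation of one of the following systems on $\mathbb R^n$.
\begin{center}
\begin{tabular}{rlll}
(I)&$G=SO(n)$&$\mathrm{Ric}(u)=0$&$u$ is a metric\\
(II)&$G=G_2$, $n=7$&$du=0$, $d*_uu=0$&$u$ is a positive $3$-form\\
(III)&$G=\Spin(7)$, $n=8$&$du=0$&$u$ is an admissible $4$-form\\
(IV)&$G=SU(m)$, $n=2m$&$\det(u_{i\bar\jmath})=1$&$u$ is a K\"ahler potential\\
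(V)&$G=Sp(r)$, $n=4r$&$\sigma^{ij}u_{i\bar k}u_{j\bar l}=\sigma^{kl}$&$u$ is a K\"ahler potential
\end{tabular}
\end{center}
Here $\sigma$ is the standard holomorphic symplectic form on $\C^{2r}$, so that (V) is the higher-dimensional version of Pleba\'nski's first equation~\cite{Ple}. Locally, these systems describe all Ricci-flat metrics with holonomy contained in $G$.

Let $u_0$ be the flat solution, which is constant in (I)--(III) and equals $|z|^2$ in (IV), (V). Put $v=u-u_0$. In case (III), $v$ stands for a $G$-equivariant local coordinate on the manifold of admissible forms. Written in terms of $v$, the equations do not contain $x$.

\begin{proposition}\label{p:FI}
The systems \textup{(I)--(V)} are formally integrable.
\end{proposition}

For (I) this is~\cite[Theorem~1]{Kru}. For (II) and (III) it follows from the involutivity proved in~\cite{Bry}. Equation (IV) is determined. System (V) is treated in Appendix~\ref{appB}.

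Thus the finite prolongations form a tower of affine bundles. We use two consequences. First, near the jet of $u_0$, the variables $x$ and the orthogonal projections of the derivatives of $v$ onto the symbol spaces are coordinates on $\E$. Second, let $B$ be a finite-dimensional local $\C$-algebra. Every formal deformation of $u_0$ that solves the system over a non-zero quotient of $B$ lifts to a solution over $B$. We call this the \emph{lifting property}.

\subsection{Natural forms and rigid classes}

\noindent\textbf{Natural forms.} Put $\widehat G=G$ in (I)--(III), $\widehat G=U(m)$ in (IV), and $\widehat G=Sp(r)Sp(1)$ in (V). A \emph{natural $q$-form} is a $\widehat G$-equivariant polynomial in $R,\nabla R,\nabla^2R,\dots$ with values in $q$-forms, regarded as a horizontal form on $\E$. Natural forms constitute a complex $(\Omega^\bullet,d)$.

We give $\nabla^jR$ the weight $j+2$. The \emph{weight} of an $(n-s)$-form is the weight of its coefficients plus $s$. Then $d$ preserves the weight. A natural form is invariant under constant rescalings of the metric exactly when its weight is $n$.

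\begin{definition}\label{def:rigid}
A form $\alpha\in\Omega^n$ of weight $n$ is \emph{rigid} if its class in $E_1^{0,n}(\E)$ is $d_1$-closed. This means that
\begin{equation}\label{rigid}
\delta\alpha=d\Theta,
\end{equation}
where $\delta$ is the variation along a solution $h$ of the linearized equation, and $\Theta$ is a horizontal form on $\E$ that is linear in a finite jet of $h$. The form $\Theta$ need not be natural or polynomial, and it may depend on $x$. We denote by $\Rig(G)$ the image of the rigid forms in $\Omega^n/d\Omega^{n-1}$.
\end{definition}

As in~\cite[Section~4]{Dru}, add an independent variable $y$ and the equation $u_y=0$. Then $\alpha$ defines a conservation law of the new system. Pulling back along the projection and restricting to $y=0$ shows that this law has a trivial cosymmetry if and only if~\eqref{rigid} holds.

\begin{remark}
The invariance conditions are automatic when the boundary term is natural. Let $\alpha$ be only $G$-equivariant, with no condition on its weight. Suppose that its variation under every deformation of the torsion-free $G$-structure is the differential of a $G$-equivariant polynomial expression. Constant rescalings and constant rotations from $\widehat G$ are such deformations. Hence the non-invariant isotypic components of $\alpha$ are exact, and the invariant component is rigid.
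\end{remark}

\subsection{Some computational formulae}

\noindent\textbf{Modules.} Let $V=\C^n\cong V^*$ and $S=\C[p]$, where $p_a=\partial/\partial x^a$ has weight $1$. Let $l(p)$ be the linearization at $u_0$. Denote by $L$ the $S$-module generated by the components of $h$ with the relations $l(p)h=0$, and by $W$ the space of these relations. We give $h$ the weight $0$ in (I)--(III) and $-2$ in (IV), (V). The space $W$ has weight at most $2$. It is $S^2V$ in (I), is contained in $\Lambda V$ in (II) and (III), and is $\C$ in (IV). In (V) it is $\Lambda^2\C^{2r}$.

Let $K^0$ be the space of Ricci-flat algebraic curvature tensors with values in $\g$. Let $K^1\subset V\otimes K^0$ be defined by the second Bianchi identity, and put
\[
K^j=(S^jV\otimes K^0)\cap(S^{j-1}V\otimes K^1),\qquad M=\bigoplus_{j\geqslant0}(K^j)^* .
\]
The $S$-module $M$ is generated in weight $2$, with relations in weight $3$. The linearized curvature gives a homomorphism $M\to L$, which is injective in all five cases by the following descriptions.

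In case (IV), $V=U\oplus U^*$ with $\dim U=m$, and $p=(\lambda,\mu)$. The Bianchi identities make the elements of $K^j$ symmetric in the holomorphic indices and in the antiholomorphic ones. These tensors are also trace-free. Hence
\begin{equation}\label{MCY}
L=A=\C[\lambda,\mu]/(\lambda\cdot\mu),\qquad M=\bigoplus_{a,b\geqslant2}A_{a,b}.
\end{equation}

In case (V), $V=U\otimes\C^2$ with $\dim U=2r$, and $K^0=S^4U$ (see~\cite{Sal}). The Bianchi identity gives $K^j=S^{j+4}U\otimes S^j\C^2$. Take $\lambda\in U$ and $\mu=(\mu^1,\mu^2)$, and let $p$ act as $\lambda\otimes\mu$. Then
\begin{equation}\label{MHK}
L=\C[\lambda_a\mu^A],\qquad M=\{f\in\C[\lambda,\mu]:\ \deg_\lambda f-\deg_\mu f=4\}.
\end{equation}
The map $M\to L$ is multiplication by $(\mu^1\mu^2)^2$, up to a constant.

In the remaining cases, let $C\subset V$ be the null cone, $\beta$ the highest root of $\g$, and $\varpi$ the highest weight of $V$. The next statement is proved in Appendix~\ref{appA}.

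\begin{proposition}\label{p:M}
In cases \textup{(I)--(III)}, the following hold.
\begin{enumerate}
\item $K^j$ is irreducible with highest weight $2\beta+j\varpi$.
\item $M$ is the module of sections of a vector bundle on $C\setminus0$, and it has a linear free resolution. Every functional on the fiber at $p$ is the curvature of a solution $h_0e^{p\cdot x}$.
\item The local cohomology $H^i_\m(M)$ at the origin vanishes in weights greater than $2-i$. In weight $2-i$, it is $\g$ for $i=2$ and zero otherwise.
\item There is an exact sequence $0\to M\to L\to S\otimes V\to(V\oplus\g)^*\to0$, whose last term has weights $-1$ and $0$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Koszul homology.} For an $S$-module $N$, let $H_s(N)$ be the homology of the Koszul complex $(\Lambda^sV\otimes N,\kappa)$, where $\Lambda^sV$ has weight $s$. Tensor products are taken over $\C$, and $p$ acts on them as $p_1+\dots+p_k$. Up to the sign of $p$ on one factor,
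\begin{equation}\label{tor}
H_s(N\otimes N')=\mathrm{Tor}^S_s(N,N').
\end{equation}
In particular, $H_0$ is a quotient of (generators of $N$)$\,\otimes N'$, and $H_1$ is a subquotient of (relations of $N$)$\,\otimes N'$. All our groups are reductive, so taking invariants commutes with homology.

\smallskip
\noindent\textbf{Leading terms.} Let $R_j$ be the projection of $\nabla^jR$ onto $K^j$. By the Ricci and Bianchi identities, $\nabla^jR-R_j$ is a polynomial in $R_0,\dots,R_{j-2}$ with no terms of degree less than two. The $R_j$ satisfy no polynomial relation. Indeed, by the lifting property, the lowest-degree part of a relation would vanish on all solutions of the linearized equation, and $M\to L$ is injective. Therefore
\begin{equation}\label{complex}
\Omega^{n-s}=\bigoplus_k(\Lambda^sV\otimes S^kM)^{\widehat G},\qquad d=\kappa+(\text{terms that increase }k).
\end{equation}
We call $k$ the \emph{degree}, and the non-zero component of lowest degree the \emph{leading term}. We identify $S^kM$ with the $\mathfrak S_k$-invariants in $M^{\otimes k}$. A $\kappa$-exact leading term can be removed by subtracting the differential of a natural form. An $(n-s)$-form of degree $k$ has weight at least $2k+s$, with equality exactly when it contains no derivatives of $R$.

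\section{Trivial characteristics and plane waves}\label{s3}

We call $p\in V$ \emph{characteristic} if $p^2=0$ in cases (I)--(IV), and if $p=\lambda\otimes\mu$ in case (V). At all other points $L$ is locally free. In (I)--(III) this holds because $G_\C\times\C^*$ is transitive on these points, and in (IV), (V) the module $L$ vanishes there. A \emph{plane wave} is a solution $h_0e^{p\cdot x}$ of the linearized equation with $p\neq0$ characteristic. Plane waves form the total space $Z$ of a vector bundle over a smooth variety. We write $p_I=\sum_{i\in I}p_i$.

\begin{definition}
Let $k\geqslant3$. A point of $Z^k$ is \emph{generic} if $p_1+\dots+p_k=0$, this sum is a submersion $Z^k\to V$ at the point, and $p_I$ is non-characteristic for $2\leqslant|I|\leqslant k-2$. An element of $M^{\otimes k}$, or its class in $H_0(M^{\otimes k})$, is \emph{null} if it vanishes on every generic $k$-tuple of plane waves.
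\end{definition}

Our aim is to show that the leading term of a rigid form is null. The difficulty is that $\Theta$ may begin in a lower degree than $\delta\alpha$. The first lemma removes its two lowest terms. We let $p$ act on $\C[x]$ by differentiation and give $x$ the weight $-1$.

\begin{lemma}\label{l:low}
The spaces $H_1(L\otimes\C[x])^G$ and $H_1(L\otimes L\otimes\C[x])^G$ vanish in weight $n$.
\end{lemma}

\begin{proof}
The first space is a subquotient of $W\otimes\C[x]$, whose weights are at most $2$. For the second, filter $\C[x]$ by the degree $t$. It suffices to show that $H_1(L\otimes L)_{n+t}\otimes S^tV$ has no invariants, where the subscript is the weight.

Let $\chi\in\g$ be the coroot of the highest root. Its eigenvalues are at most $1$ on $V$ and at most $2$ on $W$. On every irreducible constituent of $M_w$, its largest eigenvalue is $w+2$. The same is true of $L_w$ in cases (IV), (V). An invariant in $W\otimes M_w\otimes S^tV$ therefore requires $w\leqslant t$, whereas here $w\geqslant n+t-2$. By~\eqref{tor}, this settles $H_1(L\otimes M)$ in all cases, and $H_1(L\otimes L)$ in cases (IV), (V).

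In cases (I)--(III), it remains to consider $H_1(L\otimes L/M)$. By Proposition~\ref{p:M}(4), this space equals $H_2(L\otimes(V\oplus\g)^*)$. Now $H_2(M)$ has weight $4$, and $H_2(L/M)=H_3((V\oplus\g)^*)$ has weights at most $3$. So the weights of $H_2(L)$, and hence those of $H_1(L\otimes L/M)$, are at most $4<n$.
\end{proof}

Let $B=\C[\varepsilon_1,\dots,\varepsilon_k]/(\varepsilon_1^2,\dots,\varepsilon_k^2)$, with maximal ideal $\mathfrak n$, and put $\varepsilon_I=\prod_{i\in I}\varepsilon_i$.

\begin{lemma}\label{l:waves}
For $\zeta$ near a generic point of $Z^k$, the system has a formal solution over $B$ of the form
\begin{equation}\label{pert}
v\equiv\sum_{1\leqslant|I|\leqslant k-2}\varepsilon_I\,v_I(\zeta)\,e^{p_I\cdot x}\pmod{\mathfrak n^{k-1}},
\end{equation}
where the terms with $|I|=1$ are the given plane waves and the $v_I$ are holomorphic in $\zeta$.
\end{lemma}

\begin{proof}
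We use induction on $|I|$. Since the system does not contain $x$, the condition on $v_I$ reads $l(p_I)v_I=f_I$, where the vector $f_I$ is determined by the earlier terms. By the lifting property, $f_Ie^{p_I\cdot x}$ lies in the image of $l$ on formal power series. Hence $f_I$ is annihilated by all syzygies of $l$, evaluated at $p_I$. Since $L$ is locally free at $p_I$, its free resolution remains exact after this evaluation. Thus $f_I\in\operatorname{im}l(p_I)$. The rank of $l(p_I)$ is locally constant, so $v_I$ can be chosen holomorphically. Finally, for each $\zeta$ we lift the solution from $B/\mathfrak n^{k-1}$ to $B$.
\end{proof}

\begin{theorem}\label{t:null}
Let $\alpha$ be a rigid form with leading term $\alpha_k$. If $k\leqslant2$, then $\alpha_k$ is $\kappa$-exact. If $k\geqslant3$, then $\alpha_k$ is null.
\end{theorem}

\begin{proof}
The spaces $H_0(\C)$ and $H_0(M)$ have weights $0$ and $2$. The weight $n$ part of $H_0(M\otimes M)$ is a quotient of $(K^0\otimes K^{n-4})^*$, which has no invariants. This proves the first claim.

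Let $k\geqslant3$. Expand~\eqref{rigid} in a Taylor series at the jet of $u_0$ at $x=0$, using the coordinates of Section~\ref{s2}. Take the component of weight $n$ and average it over $G$. This does not change $\delta\alpha$. Since $\Theta$ has finite order, we obtain
\[
\Theta=\sum_{j\geqslant0}\Theta_j,\qquad \Theta_j\in(V\otimes L\otimes S^jL\otimes\C[x])^G,
\]
where $j$ is the degree in $v$. The form $\delta\alpha$ begins in degree $k-1\geqslant2$. Hence $\Theta_0$ is $\kappa$-closed. By Lemma~\ref{l:low}, we can remove it by subtracting an exact form from $\Theta$. The same argument then removes $\Theta_1$.

Write the solution~\eqref{pert} as $v'+\varepsilon_1h$, where $v'$ and $h$ do not contain $\varepsilon_1$. Then $h$ solves the equation linearized at $v'$. Evaluate $\varepsilon_1\delta\alpha=d(\varepsilon_1\Theta)$ on this pair. Every term of $\varepsilon_1\Theta$ has at least three factors from $\mathfrak n$. As $\mathfrak n^{k+1}=0$, the terms omitted in~\eqref{pert} do not contribute. The coefficient of $\varepsilon_1\cdots\varepsilon_k$, divided by $e^{p\cdot x}$, gives
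\begin{equation}\label{amp}
a(\zeta)=\sum_c\Big(\frac{\partial}{\partial x^c}+p_c\Big)b^c(\zeta,x).
\end{equation}
Here $p$ is the total momentum, and $a$ is a non-zero multiple of the value of $\alpha_k$ on the plane waves. The $b^c$ are polynomials in $x$ with holomorphic coefficients.

Complete $p$ to local coordinates on $Z^k$. Define a linear functional by sending $x^\gamma f(\zeta)$ to $(-\partial/\partial p)^\gamma f$, evaluated at the generic point. Since $p=0$ there, the Leibniz rule shows that this functional annihilates the right-hand side of~\eqref{amp}. Hence $a$ vanishes at that point.
\end{proof}

\section{Equations with no further rigid classes}\label{s4}

We first describe the variety of momenta for the systems (I)--(IV).

\begin{lemma}\label{l:X}
For $k\geqslant3$, the scheme $X_k=\{p_i^2=0,\ \sum p_i=0\}\subset V^k$ is reduced and irreducible. The momenta of generic $k$-tuples are dense in it.
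\end{lemma}

\begin{proof}
The equations have independent differentials unless some $p_i$ vanishes or all $p_i$ are proportional. The expected dimension is $(k-1)n-k$. The proportional configurations have dimension $n+k-3$, which is smaller by $(k-2)(n-2)-1\geqslant2$. The locus $p_i=0$ is $X_{k-1}$. By induction, starting from $\dim X_2=n-1$, its dimension is smaller by at least $n-2$. Thus $X_k$ is a complete intersection that is regular in codimension one, and so it is normal. Being a cone, it is connected, hence irreducible.

Let $2\leqslant|I|\leqslant k-2$, and choose null vectors $\xi,\xi'$ with $\xi\cdot\xi'\neq0$. Place $\xi,\xi'$ in $I$ and $-\xi,-\xi'$ outside $I$, and set the other momenta to zero. Then $p_I^2\neq0$. So each genericity condition defines a non-empty open subset.
\end{proof}

\subsection{The Einstein equations and exceptional holonomy}

In this subsection we consider (I)--(III). We regard $H_s(M^{\otimes k})$ as a module over $\C[V^k]$, and denote by $T_s$ its submodule of elements supported at the origin.

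\begin{lemma}\label{l:supp}
We have $H_s(M^{\otimes k})=T_s$ if $k\geqslant3$ and $s\geqslant1$, or if $k=2$ and $s\geqslant2$. For $k\geqslant3$, all null classes belong to $T_0$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to work near a point with $p_k\neq0$. There the last factor is a sum of copies of $S/(p_k^2)$. After $p_k$ is eliminated, the Koszul complex becomes a sum of copies of
\[
N\xrightarrow{\ f\ }N,\qquad N=M^{\otimes(k-1)},\quad f=(p_1+\dots+p_{k-1})^2 .
\]
So its homology vanishes there for $s\geqslant2$.

By Proposition~\ref{p:M}(2), $N$ is the module of sections of a vector bundle $\mathcal N$ on the irreducible variety $(C\setminus0)^{k-1}$. Let $k\geqslant3$. Then $f$ is a non-zero function on this variety. Hence $f$ is injective on $N$, and $N/fN$ embeds into the sections of $\mathcal N/f\mathcal N$. The first fact settles the case $s=1$. The second shows that a class in $H_0$ belongs to $T_0$ as soon as it vanishes where all $p_i\neq0$. On that part of $X_k$, the module $H_0$ is a vector bundle. A null class vanishes there by Proposition~\ref{p:M}(2) and Lemma~\ref{l:X}.
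\end{proof}

\begin{lemma}\label{l:weight}
Let $k\geqslant3$ and $s\geqslant0$, or $k=2$ and $s\geqslant2$. Then $T_s$ is concentrated in weight $2k+s$. As a $G\times\mathfrak S_k$-module, it is a subquotient of $\Lambda^{2k+s}V\otimes\g^{\otimes k}$.
\end{lemma}

\begin{proof}
Let $\mathbb H$ be the local hypercohomology of the Koszul complex at the origin of $V^k$. By Lemma~\ref{l:supp}, the modules $H_{s'}$ with $s'>s$ have no higher local cohomology. One of the two hypercohomology spectral sequences therefore shows that $T_s$ is a quotient of $\mathbb H^{-s}$. The other one, with the K\"unneth formula, filters $\mathbb H^{-s}$ by subquotients of sums of the spaces
\[
\Lambda^{s+i_1+\dots+i_k}V\otimes H^{i_1}_\m(M)\otimes\dots\otimes H^{i_k}_\m(M).
\]
By Proposition~\ref{p:M}(3), their weights are at most $2k+s$. Equality requires all $i_j=2$ and gives the stated module. Permutations introduce no signs, because the $i_j$ are even. Weights below $2k+s$ do not occur in $\Lambda^sV\otimes M^{\otimes k}$.
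\end{proof}

\subsection{The complex Monge--Amp\`ere equation}

In case (IV), $M$ fails to be locally free along $\lambda=0$ and $\mu=0$. We compare it with $A$ instead.

\begin{lemma}\label{l:CY}
Let $G=SU(m)$ and $3\leqslant k\leqslant m$. The null $U(m)\times\mathfrak S_k$-invariant classes of weight $n$ in $H_0(M^{\otimes k})$ vanish if $k<m$. If $k=m$, they form a space of dimension at most $\dim(S^m\g)^G$.
\end{lemma}

\begin{proof}
These classes have bidegree $(k+m,k+m)$ in $(\lambda,\mu)$. We work in this bidegree, counting the Koszul generators. By Lemma~\ref{l:X}, null classes map to zero in $H_0(A^{\otimes k})=\C[X_k]$. Consider the resolution
\[
0\to M\to A\to A/A_{\geqslant2,*}\oplus A/A_{*,\geqslant2}\to A/(A_{\geqslant2,*}+A_{*,\geqslant2})\to0 .
\]
Its $k$-th tensor power is a resolution $D^0\to D^1\to\cdots$ of $M^{\otimes k}$. So the kernel of $H_0(M^{\otimes k})\to H_0(D^0)$ is filtered by subquotients of the spaces $H_s(D^s)$, $s\geqslant1$.

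Filter $D^s$ further. Its graded pieces $T$ are tensor products of $a$ factors $A$, $b$ factors $A_{i,*}$, $c$ factors $A_{*,j}$ and $e$ factors $A_{i,j}$. Here $i,j\leqslant1$ and $s=b+c+2e$. The variables $\lambda$ act by zero on $A_{i,*}$, the variables $\mu$ act by zero on $A_{*,j}$, and both act by zero on $A_{i,j}$. The modules $A_{0,*}=\C[\mu]$ and $A_{1,*}=(U\otimes\C[\mu])/(\lambda\cdot\mu)$ are torsion-free over $\C[\mu]$, of projective dimension at most one. We examine $H_s(T)$.

Suppose that $a\geqslant1$. Since $A=S/(p^2)$, formula~\eqref{tor} gives $H_s(T)=0$ for $s\geqslant2$. For $s=1$, up to symmetry, $H_1(T)$ is the kernel of $p^2$ on $A^{\otimes(k-2)}\otimes A_{i,*}$. This module is torsion-free over the domain $A^{\otimes(k-2)}\otimes\C[\mu]$. In that domain $p^2\neq0$, because $k\geqslant3$. So the kernel is zero.

Suppose that $a=0$, so that $s=k+e\geqslant3$. The Koszul complex of $T$ is then the tensor product of a complex in $\mu$ for the $b$ factors, a complex in $\lambda$ for the $c$ factors, and the remaining $e$ factors. If $b=1$, the homology of the first complex lies in homological degrees $0,1$ and has $\mu$-degree at most $1$. If $b\geqslant2$, it lies in homological degree $0$, by torsion-freeness. The second complex behaves in the same way. Since $s\geqslant3$, one of $b,c$ must vanish, and we may assume that $c=0$. The $\lambda$-degree $k+m$ now forces the Koszul factor $\Lambda^mU$, and $\lambda$-degree one in each factor of $T$. There are three cases.

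If $b=1$, the $\mu$-degree is at most $k$, which is too small.

If $b\geqslant2$, then $s=m$ and $H_s(T)=\Lambda^mU\otimes T/(\sum\mu_i)T$. By the first fundamental theorem for $SL(U)$, its invariants are represented by polynomials in the ideal of $m\times m$ minors of $(\mu_1,\dots,\mu_k)$. Such minors exist only if $k=m$. Then $e=0$, and $\det(\mu_1,\dots,\mu_m)$ vanishes modulo $\sum\mu_i$. So there are no invariants.

If $b=0$, the $\mu$-degree likewise forces $\Lambda^mU^*$ and $T=A_{1,1}^{\otimes k}=\g^{\otimes k}$. Then $2k=s=2m$. Permutations act without signs, since these factors sit in degree two of the resolution. The invariants are $(S^m\g)^G$.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{t:CW}
Let $G$ be $SO(n)$, $G_2$, $\Spin(7)$ or $SU(m)$. Every rigid form is the sum of a characteristic form and the differential of a natural form. For even $n$, the Chern--Weil map $(S^{n/2}\g)^G\to\Rig(G)$ is an isomorphism, and for odd $n$, $\Rig(G)=0$. In particular, $\Rig(G_2)=0$, and the two Pontryagin numbers give a basis of $\Rig(\Spin(7))$.
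\end{theorem}

\begin{proof}
Let $\alpha$ be rigid, with leading term $\alpha_k$. If $2k<n$, then $\alpha_k$ is $\kappa$-exact by Theorem~\ref{t:null} and Lemmas~\ref{l:supp}--\ref{l:CY}. We remove it and repeat. This preserves rigidity, since $\delta$ commutes with $d$. For odd $n$ nothing remains. For even $n$ we are left with a null polynomial in $R$ of degree $n/2$. Lemmas~\ref{l:weight} and~\ref{l:CY} then give $\dim\Rig(G)\leqslant\dim(S^{n/2}\g)^G$.

The Euler, Pontryagin and Chern forms are rigid by the transgression formula. It remains to separate them by integration. For $j\geqslant2$, a smooth hypersurface $Y_j\subset\C P^{j+1}$ of degree $j+2$ carries a Calabi--Yau metric~\cite{Yau}. Its power-sum Chern number is $(j+2)^2-(j+2)^{j+1}\neq0$. By Thom's argument~\cite[\S16]{MS}, products of the $Y_j$ separate the Chern numbers that do not involve $c_1$, and products with all $j$ even separate the Pontryagin numbers. This settles $SU(m)$. It also settles $\Spin(7)$, which contains $SU(4)$ and has two independent quartic invariants. For $SO(n)$, reversing the orientation separates the Euler number from the Pontryagin numbers. The Euler number is non-zero on one of these products, because it is a top Chern number.
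\end{proof}

The same lemmas determine the natural conservation laws of the systems themselves. No assumption on the characteristic or the weight is needed.

\begin{theorem}\label{t:lower}
Let $G$ be $SO(n)$, $G_2$ or $\Spin(7)$, and let $q<n$. Every closed natural $q$-form is the sum of a $G$-invariant parallel form, a polynomial in the Pontryagin forms, and the differential of a natural form.
\end{theorem}

\begin{proof}
Put $s=n-q\geqslant1$. We first check that $H_s(M^{\otimes k})^G$ is concentrated in weight $2k+s$. For $k=0$ this is clear, and for $k=1$ it follows from the linear resolution. For $k=2$, $s=1$, it follows from~\eqref{tor}. Indeed, the relations of $M$ form the complement of the Cartan component in $(V\otimes K^0)^*$, which contains no $K^j$ with $j\geqslant1$. The other cases are covered by Lemmas~\ref{l:supp} and~\ref{l:weight}.

After removing exact leading terms, we may thus assume that the form $\alpha$ is a polynomial of degree $k$ in $R$ alone, with $\kappa\alpha=0$. If $k=0$, it is parallel. If $k=1$, it vanishes, since $2\beta$ is not a weight of $\Lambda V$. Let $k\geqslant2$ and $\alpha\neq0$. Then $q\geqslant2k$, by Lemma~\ref{l:weight} or, when $k=2$ and $s=1$, because $n\geqslant5$.

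The space $K^0$ is spanned by the tensors $F^2=F\otimes F$, where $F$ is conjugate to the root vector $e_\beta$. Each such $F$ is the bivector of an isotropic plane, and $\xi\otimes F^2\in K^1$ for all $\xi$ in this plane (Appendix~\ref{appA}). So $\kappa\alpha=0$ implies that $\xi\wedge\alpha(F_1^2,\dots,F_k^2)=0$ for all $\xi$ in the sum $\Pi$ of the $k$ planes.

Suppose that $G=SO(n)$ or $k=2$. For general $F_i$, the space $\Pi$ is non-degenerate of dimension $2k$, and its pointwise stabilizer in $G_\C$ acts on $\Pi^\perp$ as $SO(\Pi^\perp)$. For the exceptional groups, this follows because a general pair is conjugate to multiples of $(e_\beta,e_{-\beta})$. The centralizer of that pair acts on $\Pi^\perp$ as $SO(3)$ for $G_2$ and as $SO(4)$ for $\Spin(7)$. The value of $\alpha$ is therefore the product of $F_1\wedge\dots\wedge F_k$ and an $SO(\Pi^\perp)$-invariant form on $\Pi^\perp$. Since $q<n$, we get $q=2k$. If $k=2$, then $\alpha$ is determined by its value at $(e_\beta,e_{-\beta})$, so it is a multiple of the first Pontryagin form.

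For the exceptional groups and $k\geqslant3$, the only other possibility is $k=3$, $q=7$, $G=\Spin(7)$. It is excluded because $-1\in\Spin(7)$. Thus $q=2k$ in all cases. For $k\geqslant3$, Lemma~\ref{l:weight} bounds the dimension of the space of such $\alpha$ by $\dim(S^k\g)^G$. For the exceptional groups $k=3$, and this number is zero. For $SO(n)$, the bound is attained by the Pontryagin monomials, which are separated by products of the $Y_j$ with tori.
\end{proof}

\section{The hyperk\"ahler equation and graph homology}\label{s5}

\subsection{Rozansky--Witten forms}

We recall the construction, following~\cite[Section~2]{HS}. The curvature of a solution of (V) is a $\bar\partial$-closed $(0,1)$-form $\Phi$ with values in $S^3U$. Its derivative $\Phi'=\nabla^{1,0}\Phi$ takes values in $S^4U$. Let $\Gamma$ be an oriented trivalent graph with $2r$ vertices, not necessarily connected. Let $\Gamma'$ have one four-valent vertex and $2r-2$ trivalent ones. Contraction with $\sigma$ along the edges gives
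\[
\RW_\Gamma=\Gamma(\Phi,\dots,\Phi)\wedge\sigma^r,\qquad
\eta_{\Gamma'}=\Gamma'(\Phi',\Phi,\dots,\Phi)\wedge\sigma^r .
\]
If $\Gamma_1,\Gamma_2,\Gamma_3$ are the three expansions of the four-valent vertex, then, up to a non-zero constant,
\begin{equation}\label{IHX}
d\eta_{\Gamma'}=\RW_{\Gamma_1}+\RW_{\Gamma_2}+\RW_{\Gamma_3}.
\end{equation}
This is the IHX relation. The form $\RW_\Gamma$ is $Sp(1)$-invariant, because $Sp(1)$ acts trivially on $K^0$. Hence~\eqref{IHX} also holds for the $Sp(1)$-average $\bar\eta_{\Gamma'}\in\Omega^{n-1}$ of $\eta_{\Gamma'}$.

The forms $\RW_\Gamma$ are rigid. Indeed, a variation of $u$ fixes the complex structure and $\sigma$. It changes the connection by a section $\Psi$ of $S^3U$ that is linear in $\nabla^3h$. Thus $\delta\Phi=\bar\partial\Psi$, and $\delta\RW_\Gamma$ is the differential of a sum of terms $\pm\Gamma(\Phi,\dots,\Psi,\dots,\Phi)\wedge\sigma^r$. We obtain a linear map
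\begin{equation}\label{RWmap}
\RW\colon\mathcal A_r\to\Rig(Sp(r)).
\end{equation}

Let us translate this into the language of~\eqref{MHK}. A graph with ordered vertices and directed edges defines the monomial $\Gamma(\lambda)=\prod\sigma(\lambda_i,\lambda_j)$, the product being over the edges. Up to a non-zero constant, $\RW_\Gamma$ is the symmetrization of
\begin{equation}\label{symbol}
\det(\lambda_1,\dots,\lambda_{2r})\,\Gamma(\lambda).
\end{equation}
For $k\leqslant2r$, the $Sp(U)$-invariants of $\lambda_1,\dots,\lambda_k$ are freely generated by the $\sigma(\lambda_i,\lambda_j)$, $i<j$. So the only linear relations among the forms $\RW_\Gamma$ in $\Omega^n$ are those of antisymmetry.

\subsection{Koszul homology}

By~\eqref{MHK}, the Koszul complex of $M^{\otimes k}$ is a direct summand of
\[
\mathcal K=\Lambda(\theta^1,\theta^2)\otimes\C[\lambda_1,\dots,\lambda_k,\mu_1,\dots,\mu_k],\qquad
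\kappa\theta^A=\sum_i\lambda_i\mu_i^A,
\]
where $\theta^1,\theta^2$ are $U$-valued odd variables. The summand is selected by $\deg_{\lambda_i}-\deg_{\mu_i}=4$ for all $i$. Let $\mathcal K(b)$ be the $SL_2$-invariant part of $\mathcal K$ of total degree $2b$ in $\theta$ and $\mu$. The weight $n$ corresponds to $b=2r-k$. Denote by $X'_k$ the variety of solutions of $\sum\lambda_i\otimes\mu_i=0$ for which the $\mu_i$ span $\C^2$.

The homology of complexes of this kind is computed in~\cite{SSW}. We give a direct proof of the part that we need.

\begin{lemma}\label{l:Gr}
Let $3\leqslant k\leqslant2r$, and put $P=\C[\lambda_1,\dots,\lambda_k]$.
\begin{enumerate}
\item If $b\geqslant1$, then $H_0(\mathcal K(b))$ embeds into the functions on $X_k'$.
\item If $b\geqslant2$, then $H_1(\mathcal K(b))=0$.
\item The $P$-module $H_1(\mathcal K(1))$ is generated by the components of the $\Lambda^kU$-valued cycles
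\[
z_{jl}=\epsilon_{AB}\,(\lambda_1\wedge\dots\wedge\lambda_{j-1}\wedge\theta^A\wedge\lambda_{j+1}\wedge\dots\wedge\lambda_k)\,\mu_l^B+(j\leftrightarrow l).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Outside a subset of codimension $k-1\geqslant2$, the vectors $\mu^1,\mu^2\in\C^k$ span a plane. Let $\mathcal T$ be the tautological bundle on $\mathrm{Gr}(2,k)$. Then $\mathcal K(b)$ is the complex of global sections of
\[
P\otimes\Lambda^s(U\otimes\mathcal T)\otimes\mathcal O(b).
\]
This complex of sheaves resolves $S(U\otimes\C^k/\mathcal T)\otimes\mathcal O(b)$, whose sections are functions on $X'_k$.

By Cauchy's formula, its $s$-th term is the sum of the sheaves $P\otimes S_{\nu'}U\otimes S_\nu\mathcal T\otimes\mathcal O(b)$, where $\nu=(\nu_1,\nu_2)$ is a partition of $s$ and $\nu'$ is its transpose. In Bott's theorem~\cite{Bott}, the $\rho$-shifted weight of $S_\nu\mathcal T\otimes\mathcal O(b)$ is
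\[
(b-\nu_2+k-1,\ b-\nu_1+k-2,\ k-3,\dots,1,0).
\]
So cohomology in a degree $j>0$ occurs only if $j=k-2$ and $\nu_1\geqslant b+k-1$, or if $j=2k-4$ and $\nu_2\geqslant b+k$. In both cases $s-j\geqslant b+1$. Equality holds only for $\nu=(b+k-1,0)$ and $j=k-2$.

In the hypercohomology spectral sequence, the bottom row consists of the spaces $H_i(\mathcal K(b))$. A differential that ends in $H_i$ starts at a term with $j>0$ and $s-j=i+1$. The abutment vanishes in negative degrees. This proves the first two claims.

For $b=1$, the same argument shows that $H_1$ is a quotient of $P\otimes\Lambda^kU\otimes H^{k-2}(S^k\mathcal T\otimes\mathcal O(1))$. Hence $H_1$ is generated by its part of degree $k$ in $U$, and this part is irreducible or zero as a $GL(U)\times GL_k$-module. The $z_{jl}$ are cycles, because $\epsilon_{AB}\mu_j^A\mu_l^B$ is skew in $j,l$. Their components span a non-zero submodule of type $\Lambda^kU$. They are not boundaries, since the term $s=2$ of $\mathcal K(1)$ is $S^2U\otimes P$, which does not contain $\Lambda^kU$ by Pieri's rule. Therefore they generate $H_1$.
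\end{proof}

\begin{lemma}\label{l:H1}
The weight $n$ part of $H_1(S^kM)^{\widehat G}$ vanishes for $k\leqslant2r-2$. For $k=2r-1$, it is spanned by the classes of the forms $\bar\eta_{\Gamma'}$.
\end{lemma}

\begin{proof}
For $k\leqslant1$, the weights of $H_1$ are at most $3$. For $k=2$, formula~\eqref{tor} gives a subquotient of $(V\otimes K^0\otimes K^{n-5})^*$, which has no invariants because $n\geqslant8$. For $3\leqslant k\leqslant2r-2$, we apply Lemma~\ref{l:Gr}(2).

Let $k=2r-1$, so that $\Lambda^kU\cong U^*$. The $Sp(U)$-covariants with values in $U$ are generated over the invariants by $\lambda_1,\dots,\lambda_k$. By Lemma~\ref{l:Gr}(3), the invariant classes are therefore generated by the elements $z_{jl}\wedge\lambda_i$. Each of these is a multiple of one of
\[
y_l=\epsilon_{AB}\det(\theta^A,\lambda_1,\dots,\lambda_k)\,\mu_l^B .
\]
The conditions $\deg_{\lambda_i}-\deg_{\mu_i}=4$ force the coefficient of $y_l$ to be quartic in $\lambda_l$ and cubic in the other $\lambda_i$. It is thus a combination of monomials $\Gamma'(\lambda)$.

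On the other hand, $\eta_{\Gamma'}$ is a non-zero multiple of the symmetrization of $\Gamma'(\lambda)\det(\theta^2,\lambda_1,\dots,\lambda_k)\mu_l^1$. Here the indices $1$ and $2$ correspond to $\partial$ and $\bar\partial$. The $Sp(1)$-average of this expression is $-\frac12\Gamma'(\lambda)y_l$, which proves the claim.
\end{proof}

We can now identify all rigid classes of the hyperk\"ahler equation.

\begin{theorem}\label{t:HK}
The map $\RW\colon\mathcal A_r\to\Rig(Sp(r))$ is an isomorphism.
\end{theorem}

\begin{proof}
We begin with surjectivity. The variety $X_k'$ is a vector bundle over the space of $k\times2$ matrices of rank two, so it is irreducible. For $k\geqslant3$, a general point of $X_k'$ gives a generic $k$-tuple of plane waves with all $\mu_i^1\mu_i^2\neq0$. Indeed, the submersion condition holds because the $\mu_i$ span $\C^2$. The conditions on the $p_I$ are checked as in Lemma~\ref{l:X}, using two tensors of rank one whose sum has rank two. Consequently, a null element vanishes on all of $X_k'$.

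Let $\alpha$ be rigid. By Theorem~\ref{t:null} and Lemma~\ref{l:Gr}(1), its leading term is $\kappa$-exact as long as $k<2r$. After removing such terms, we are left with a symmetric polynomial $F(\lambda_1,\dots,\lambda_{2r})$, quartic in each argument. It is a polynomial in the entries of the skew matrix $\sigma(\lambda_i,\lambda_j)$. Since $F$ is null, it vanishes whenever the $\lambda_i$ satisfy two independent linear relations. Every singular skew matrix of size $2r$ has rank at most $2r-2$, and so it arises from such vectors. Hence $F$ is divisible by the Pfaffian, which is irreducible and equals $\pm\det(\lambda_1,\dots,\lambda_{2r})$. The quotient is cubic in each $\lambda_i$, so it is a combination of trivalent graphs. By~\eqref{symbol}, the class of $\alpha$ lies in the image of~\eqref{RWmap}.

For injectivity, suppose that $\RW_\Gamma=d\eta$, where $\Gamma$ is a combination of graphs and $\eta\in\Omega^{n-1}$ has weight $n$. The terms of $\eta$ have degree at most $2r-1$, while $\RW_\Gamma$ has degree $2r$. So the leading term of $\eta$ is $\kappa$-closed. By Lemma~\ref{l:H1}, subtracting exact forms from $\eta$ reduces it to a combination of the $\bar\eta_{\Gamma'}$. By~\eqref{IHX}, we then have $\RW_\Gamma=\RW_\Delta$ in $\Omega^n$, where $\Delta$ is a combination of IHX relations. As noted after~\eqref{symbol}, this means that $\Gamma=\Delta$ modulo antisymmetry. Hence $\Gamma=0$ in $\mathcal A_r$.
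\end{proof}

\begin{remark}
In Theorems~\ref{t:CW} and~\ref{t:HK}, non-triviality refers to natural primitives, which are defined globally on every solution. In a coordinate chart, all these forms have primitives of Chern--Simons type. In this respect they differ from the example of~\cite{Dru}. The theorems also show that $\Theta$ in~\eqref{rigid} can always be chosen to be natural.
\end{remark}

\section{Conclusion}

Among the Ricci-flat geometries on Berger's list, only the hyperk\"ahler one has rigid curvature integrals other than characteristic numbers. The Rozansky--Witten construction gives all of them. Every linear identity among these invariants that comes from integrating a natural divergence follows from antisymmetry and IHX.

Condition~\eqref{rigid} is local, so our results do not cover integrals that are constant on moduli spaces of compact manifolds for purely global reasons. One may also replace (V) by the system $d\omega_1=d\omega_2=d\omega_3=0$ for the three K\"ahler forms in arbitrary coordinates. A form that is rigid for this system is rigid for (V). By Theorem~\ref{t:HK}, such forms define a subspace of $\mathcal A_r$ containing the Chern numbers. We have not determined this subspace. Another open problem is the hyperk\"ahler analogue of Theorem~\ref{t:lower}, where the construction of~\cite{Kon} suggests that graphs of higher valence should appear.

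\appendix

\section{The curvature module}\label{appA}

We prove Proposition~\ref{p:M}. In all three cases, $K^0$ is irreducible with highest weight $2\beta$ (see~\cite{Sal}). The root vector $e_\beta$ acts on $V$ with rank two and square zero. So it is the bivector of an isotropic plane. This plane is stable under the Borel subgroup, and therefore contains the highest weight vector. For $\xi$ in the plane, $\xi\wedge e_\beta=0$, whence $\xi\otimes e_\beta^2\in K^1$. Thus $K^1$ contains the Cartan component of $V\otimes K^0$.

For $SO(n)$, it is classical that $K^1$ equals this component. For the other groups, choose an orthonormal basis $X_a$ of $\mathfrak{so}(n)$ adapted to $\g\oplus\g^\perp$. The operator $\sum X_a\otimes X_a$ on $V\otimes S^2\mathfrak{so}(n)$ is a scalar on the space $K^1$ of $SO(n)$. Since $[\g^\perp,\g]\subset\g^\perp$, its terms with $X_a\in\g^\perp$ map $V\otimes S^2\g$ into the orthogonal complement of this subspace. Hence the partial sum over $\g$ is a scalar on the space $K^1$ of $G$. So is the Casimir operator of $\g$. Its eigenvalue on the Cartan component is strictly greater than on the other components of $V\otimes K^0$. Therefore $K^1$ is the Cartan component.

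The group $G_\C$ acts transitively on the quadric $Q=\mathbb P(C)$. Let $\mathcal F$ be the irreducible homogeneous bundle on $Q$ whose space of sections has highest weight $2\beta$. Bott's theorem~\cite{Bott}, applied to $2\beta+t\varpi$, shows that $H^0(\mathcal F(t))$ is irreducible with this highest weight for $t\geqslant0$, and is zero for $t<0$. The higher cohomology is non-zero only in the following cases.
\begin{center}
\begin{tabular}{ll}
$SO(n)$:& $H^1$ for $t=-2,-3$;\quad $H^{n-3}$ for $t=1-n,-n$;\quad $H^{n-2}$ for $t\leqslant-n-2$.\\[2pt]
$G_2$:& $H^1$ for $t=-2,-3$;\quad $H^2$ for $t=-5$;\quad $H^3$ for $t=-6$;\\
& $H^4$ for $t=-8,-9$;\quad $H^5$ for $t\leqslant-11$.\\[2pt]
$\Spin(7)$:& $H^1$ for $t=-2,-3$;\quad $H^3$ for $t=-6$;\quad $H^6$ for $t\leqslant-10$.
\end{tabular}
\end{center}
In each case $H^1(\mathcal F(-2))=\g$.

Put $M'=\bigoplus_tH^0(\mathcal F(t))$, with the summand $t$ in weight $t+2$. Then $H^0_\m(M')=H^1_\m(M')=0$, and $H^i_\m(M')=\bigoplus_tH^{i-1}(\mathcal F(t))$ for $i\geqslant2$. The table gives the third claim for $M'$. By the Eisenbud--Goto criterion~\cite{EG}, $M'$ is generated in weight $2$ and has a linear resolution. Thus $M'$ and $M$ have the same generators and relations, and $M\cong M'$.

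Finally, a solution of the linearized equation is represented by a $V$-valued $1$-form $\vartheta$ and a $\g$-valued $1$-form $\omega$ with $d\vartheta+\omega\wedge dx=0$. Its curvature $d\omega$ takes values in $K^0$. The pair is defined up to adding $(-\gamma\,dx,d\gamma)$ with $\g$-valued $\gamma$. By the Poincar\'e lemma and the first Bianchi identity, every closed $K^0$-valued polynomial is the curvature of such a pair. The same holds for exponentials $e^{p\cdot x}$ with $p\neq0$. If $d\omega=0$, the pair is equivalent to $(d\xi,0)$ for a vector field $\xi$. The vector fields that give the zero solution form $V\oplus\g$. Passing to graded duals gives the fourth claim.

\section{Formal integrability of the Pleba\'nski system}\label{appB}

Let $\{\,,\}$ be the holomorphic Poisson bracket of $\sigma$. System (V) can be written as $F=0$, where the $(0,2)$-form $F$ equals $\{\bar\partial u,\bar\partial u\}$ minus a constant form. Identically in $u$,
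\begin{equation}\label{bianchi}
\bar\partial F=0,\qquad\{\bar\partial u,F\}=0,
\end{equation}
the second identity being the Jacobi identity.

A linear symplectic transformation brings any positive Hermitian symplectic matrix to the identity. So the symbol at every point is that of the flat solution. It is given by the $2\times2$ minors of $p\in U\otimes\C^2$, that is, by $p^1\wedge p^2$. By the Eagon--Northcott resolution, the syzygies of these minors are generated by exterior multiplication by $p^1$ and by $p^2$. These are the symbols of the two identities~\eqref{bianchi}.

Suppose that $F$ vanishes to some positive order at a point. By~\eqref{bianchi}, its lowest Taylor term is annihilated by all the syzygies. That term therefore lies in the image of the prolonged symbol, and it can be removed by changing the next Taylor term of $u$. The correction can be taken real, since the condition that a Hermitian matrix be symplectic is preserved by conjugation. Thus every finite jet of a solution extends to the next order, and the symbols have constant rank. The system is formally integrable.

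\end{document}
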